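\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Flux}{Flux}
\newcommand{\sub}[1]{\stepcounter{theorem}\subsection{#1}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}
\renewcommand{\thesubsection}{\thetheorem}

\title[Constant mean curvature annuli in $\Sp^2\times\RR$]{Embedded constant mean curvature annuli in $\Sp^2\times\RR$ are unduloids}
\author{Claude}
\date{Autonomous unpublished manuscript}

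\begin{abstract}
We prove that, for each $H>0$, every properly embedded annulus of constant mean curvature $H$ in $\Sp^2\times\RR$ belongs to an explicit two-parameter family of unduloids. For a properly embedded surface of mean curvature $H$ and any finite genus, each end converges exponentially to one of these unduloids. No symmetry, confinement or curvature bound is assumed.
\end{abstract}
\maketitle

\section{Introduction}

Properly embedded surfaces of finite topology and nonzero constant mean curvature in $\RR^3$ are well understood at infinity. Each end stays near a line \cite{Mee88} and converges exponentially to a Delaunay unduloid, and the unduloids (including the cylinders) are the only annuli \cite{KKS89}. There is a parallel theory in hyperbolic space \cite{KKMS92}. Both theories depend on Alexandrov reflection. In what follows, an ``$H$-surface'' is a connected surface without boundary whose principal curvatures have constant sum $2H$.

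In $\Sp^2\times\RR$, a surface with one end going up and another going down meets every horizontal sphere, and it may meet every vertical totally geodesic cylinder. Reflection then has no starting position. For minimal surfaces, whose theory was developed in \cite{Ros02} and \cite{MR05}, Rosenberg asked two questions that make sense for every $H$:
\begin{enumerate}
\item Do the properly embedded annuli all lie in one explicit family?
\item Does that family also describe the ends of surfaces of higher genus?
\end{enumerate}
When $H=0$ the family in question consists of the annuli foliated by circles \cite{Hau06}. Hoffman and White \cite{HW09} settled both questions for minimal surfaces containing a vertical line. Hauswirth, Kilian and Schmidt \cite{HKS20} then settled the first question for all minimal annuli, using integrable systems.

For $H>0$, the known examples include the rotational unduloids \cite{PR99}, tubes invariant under screw motions \cite{Kas22}, \cite{KT24}, and the horizontal unduloids of Manzano and Torralbo \cite{MT22}, which lie in a slab. The closest classification theorem we know of is Mazet's \cite{Maz15}. As explained in \cite{MT22}, it gives rotational symmetry for surfaces that lie over a hemisphere of $\Sp^2$. The screw-motion tubes show that rotational symmetry fails without such a hypothesis.

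Here we answer both questions, for every $H>0$ and with no additional hypothesis.

\sub{Unduloids}\label{unduloids}
Let $\Sp^2$ be the unit sphere in $\RR^3$, and write points of $N=\Sp^2\times\RR$ as $(G,h)$. Fix $H>0$ and put
\[
 b=\sqrt{1+4H^2},\qquad k=\frac b{2H}.
\]
To a real number $C$ we associate
\[
 a=\sqrt{b^2C^2+4H},\qquad R=\sqrt{4H^2C^2+4H}.
\]
For $\omega\in\Sp^2$ and $z\in\RR$, the inequality
\begin{equation}\label{ball}
 \frac Rk\cosh k(h-z)\le a\ip{\omega}{G}+\frac Cb
\end{equation}
defines a rotationally symmetric topological ball in $N$ with center $(\omega,z)$.

Let $j_1,j_2\ge0$ satisfy $j_1^2+j_2^2\ge16H$. Let $C(y)$ be the solution of
\begin{equation}\label{Ceq}
 16H^2\,C'^2=j_1^2R^2+j_2^2a^2-4a^2R^2
\end{equation}
that oscillates between the two real roots of the right side. (It is a Jacobi elliptic function, and it vanishes identically if $j_1^2+j_2^2=16H$.) Let $\omega(y)$ move along a great circle with speed $j_1/a^2$, and let $z'=j_2/(kR^2)$. The \emph{unduloid} $U(j_1,j_2)$ is the envelope of the resulting one-parameter family of balls \eqref{ball}.

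By Lemma~\ref{envelope}, it is a complete immersed $H$-annulus. It is periodic under a screw motion and symmetric in the vertical cylinder containing the centers of the balls. It is proper if $j_2>0$. It is rotational if $j_1=0$, and it is a screw-motion tube if $j_1^2+j_2^2=16H$.

Our main result is the following.

\begin{theorem}\label{main}
Let $H>0$, and let $M$ be a noncompact, properly embedded $H$-surface of finite genus in $\Sp^2\times\RR$. Then $M$ has finite topology and bounded curvature, and:
\begin{enumerate}
\item Each end of $M$ is exponentially asymptotic to an unduloid congruent to some $U(j_1,j_2)$ with $j_2>0$.
\item If $M$ is an annulus, then $M$ is congruent to some $U(j_1,j_2)$ with $j_2>0$.
\item At least one end of $M$ goes up and at least one goes down. If $M$ has exactly two ends, then the two unduloids in \textup{(1)} differ by a rotation of $\Sp^2$ and a vertical translation.
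\end{enumerate}
\end{theorem}

\begin{remarks}
Statement (1) means that a subend is the normal graph, over an end of the unduloid, of a function that decays exponentially together with all its derivatives.

For each $j_2\ge4\sqrt H$, the surface $U(j_1,j_2)$ is embedded when $j_1$ is small. Thus the embedded annuli do depend on two parameters. We do not determine the exact set of parameters for which $U(j_1,j_2)$ is embedded.

Like \cite{HW09}, we measure the distance from the model surfaces by a nonnegative quantity that obeys a maximum principle. Our quantity comes from inscribed balls, following Andrews \cite{And12}, Brendle \cite{Bre13} and Andrews--Li \cite{AL15}. The new point is that the balls \eqref{ball}, which depend on $H$ and are not geodesic balls, make this method work in $\Sp^2\times\RR$. The resulting inequality, Lemma~\ref{key}, holds in any topology. It also yields the area and curvature estimates that noncompact surfaces require.
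\end{remarks}

\section{Balls and their envelopes}

\sub{A linear model}
We represent balls by null vectors, as in Lie sphere geometry. Give $\VV=\RR^3\oplus\RR^{1,1}\oplus\RR$ the inner product with signs $(+,+,+)$, $(+,-)$, $(-)$. Let $\Lambda$ be the self-adjoint map that multiplies the three summands by $2H$, $b^2/2H$ and $0$. Put
\[
 m(h)=k^{-1}(\sinh kh,\cosh kh),\quad X=(G,m(h),0),\quad \Phi=(G,m(h),1/b),\quad \eta=\Lambda\Phi .
\]
Then $\Phi$ embeds $N$ isometrically in the null cone, and we use it to regard tangent vectors to $N$ as elements of $\VV$. Isometries of $N$ act linearly on $\VV$ and commute with $\Lambda$. The vectors $\eta$, $X$, $\Phi-X$ are orthogonal to $TN$ and to each other, with $\ip\eta\eta=-1$ and $\ip XX=b^{-2}$. Moreover
\begin{equation}\label{Lambda}
 \Lambda\ee=2H\ee+\frac{dh(\ee)}{2H}\,\partial_h\quad(\ee\in TN),\qquad
 \Lambda\eta=\Bigl(4H+\frac1{2H}\Bigr)\eta-b^2X .
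\end{equation}
For distinct points $p,p'\in N$, with primes denoting values at $p'$, we have
\[
 \rho:=-\ip\Phi{\Phi'}=1-\ip G{G'}+k^{-2}\bigl(\cosh k(h-h')-1\bigr)>0 .
\]

For $s\in\VV$ let $Z_s=\ip s\Phi$, a function on $N$. Let $\Bb$ be the set of vectors
\[
 s=(-a\omega,\,-Rk\,m(z),\,C),\qquad \omega\in\Sp^2,\quad z,C\in\RR .
\]
These are exactly the vectors such that $\ip ss=0$, $\ip{\Lambda s}s=-2$, and $Z_s\to+\infty$ as $|h|\to\infty$. For $s\in\Bb$, the set $B_s=\{Z_s\le0\}$ is the ball \eqref{ball}. Writing $c=bC/a\in(-1,1)$ and $u=\ip\omega G$, it is
\[
 2H\sqrt{b^2-c^2}\,\cosh k(h-z)\le b^2u+c .
\]
This inequality is strict at the center, fails when $u=-1$, and implies $b^2u+c>4H^2|c|$. In particular $B_s$ is a topological ball on which $w:=u+c>0$.

On $\partial B_s$ put
\[
 G^\perp=G-u\omega,\qquad \zeta=k^{-1}\sinh k(h-z),\qquad W=\frac{1+cu}{\sqrt{b^2-c^2}} .
\]
Eliminating $\cosh k(h-z)$ by means of the equation of $\partial B_s$, we find $\ip s\eta=aw/2H$ and, for any two points of $\partial B_s$,
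\begin{equation}\label{ballids}
\begin{aligned}
 \rho&=WW'-\ip{G^\perp}{G'^\perp}-\zeta\zeta', & W^2&=|G^\perp|^2+\zeta^2,\\
 (b^2-c^2)WW'&=ww'+(1-c^2)(1-uu'),\quad & w^2&=4H^2|G^\perp|^2+(b^2-c^2)\zeta^2 .
\end{aligned}
\end{equation}
Thus $\xi=(G^\perp,\zeta)/W$ identifies $\partial B_s$ with a unit sphere, and $\rho=WW'(1-\ip\xi{\xi'})$. The metric of $\partial B_s$ is therefore $W^2$ times the round metric.

\sub{Tangent balls}\label{tangent}
Let $n$ be a unit vector at $p\in N$. Put
\begin{gather*}
 \nu=dh(n),\qquad T=\partial_h-\nu n,\qquad \beta=\frac{\nu T}{2H},\qquad \ell=n-\eta,\\
 \kappa=2H+\frac{\nu^2}{2H},\qquad \sigma=-H-\frac{|T|^2}{4H}.
\end{gather*}
For $\mu\in\RR$, let $\varphi=\sigma+\mu$ and
\[
 s=s(p,\mu)=\ell-\varphi\,\Phi .
\]
This is a null vector with $\ip s\eta=1$. The function $Z_s$ vanishes at $p$ and has gradient $n$ there. By \eqref{Lambda},
\begin{equation}\label{Lambdas}
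 \Lambda s=\beta+\kappa s+\kappa\varphi\,\Phi+(\sigma-\mu)\eta+b^2X,
 \qquad\text{so}\qquad \ip{\Lambda s}s=-2\mu .
\end{equation}
On the vertical line through $p=(G,h)$,
\begin{equation}\label{vertical}
 Z_s(G,h+r)=\Bigl(\mu+\frac{b^2+\nu^2}{4H}\Bigr)\frac{\cosh kr-1}{k^2}+\nu\,\frac{\sinh kr}k .
\end{equation}
Since $(b^2+\nu^2)/4H>k|\nu|$, it follows that $Z_s\to+\infty$ as $|h|\to\infty$ whenever $\mu\ge0$. Hence $s/\sqrt\mu\in\Bb$ if $\mu>0$.

Conversely, let $s\in\Bb$ and $p\in\partial B_s$. Because $s$ is null and orthogonal to $\Phi$, its $TN$-component has length $\theta:=\ip s\eta>0$. Thus $s=\theta\,s(p,\mu)$ for some $\mu$, where $n$ is the outward normal to $B_s$. Using \eqref{Lambdas} and comparing last coordinates, we get
\begin{equation}\label{muphi}
 \theta=\frac{aw}{2H},\qquad \mu=\theta^{-2}=\frac{H(1-c^2)}{w^2},\qquad \varphi=-\frac{2Hc}w .
\end{equation}

Now let $\Sigma$ be a surface through $p$ with unit normal $n$, metric $g$, shape operator $A=\nabla n$ and mean curvature $H_\Sigma$. We identify tensors by means of $g$, and put
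\[
 S=A-2Hg-\frac{T\otimes T}{2H}.
\]
Its trace is $2\sigma+2(H_\Sigma-H)$. From \eqref{Lambda} we obtain, on $\Sigma$,
\begin{equation}\label{structure}
 d\ell=d\Phi\circ S-\beta\,\ell,\qquad \nabla^2\Phi=-A\,\ell-S\,\eta-b^2g\,X .
\end{equation}
Consequently, for $s=s(p,\mu)$,
\begin{equation}\label{hess}
 \nabla^2Z_s=\varphi g-S\quad\text{and}\quad \Delta Z_s=2\mu-2(H_\Sigma-H)\qquad\text{at }p.
\end{equation}
In particular, $\partial B_s$ has mean curvature $H+\mu$, with $\mu$ as in \eqref{muphi}. We also note that
\begin{equation}\label{perp}
 \{\Phi,s\}^\perp=T_p\Sigma\oplus\Span(\Phi,s),
\end{equation}
and that projection of this space to $T_p\Sigma$ preserves inner products.

\sub{The unduloid equation}\label{ode}
In this subsection and the next lemma, primes denote derivatives in $y$. Let $\Pp$ be the set of $(s,s')\in T\Bb$ with $\ip{s'}{s'}=4$. The equation
\begin{equation}\label{ODE}
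 s''=2\Lambda s+\alpha s,\qquad \alpha=\ip{\Lambda s}{\Lambda s}+\tfrac12\ip{\Lambda s'}{s'},
\end{equation}
defines a flow on $\Pp$, since $\alpha$ is the unique coefficient for which the constraints are preserved. In each summand of $\VV$ the vector $s''$ is a multiple of $s$. Hence
\[
 J=a^2\,\omega\times\omega'\qquad\text{and}\qquad j_2=kR^2z'
\]
are constant. Put $j_1=|J|$. Since $a'^2-R'^2-C'^2=-16H^2C'^2/(a^2R^2)$, the condition $\ip{s'}{s'}=4$ is equation \eqref{Ceq}. Expanded, it reads $C'^2=e_0+e_1C^2-b^2C^4$, where
\[
 e_0=\frac{j_1^2+j_2^2-16H}{4H},\qquad e_1=\frac{4H^2j_1^2+b^2j_2^2-16H(b^2+4H^2)}{16H^2}.
\]
Differentiating gives
\begin{equation}\label{duffing}
 C''=e_1C-2b^2C^3,
\end{equation}
first where $C'\neq0$ and then, by density, on all of $\Pp$.

If $e_0\le0$, then $e_1<0$. So $e_0\ge0$ on $\Pp$, and either $C\equiv0$ or $C$ oscillates between two simple roots. Thus, up to isometries and substitutions $y\mapsto\pm y+\text{const}$, the solutions of \eqref{ODE} are the families of balls in \S\ref{unduloids}.

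\begin{lemma}\label{envelope}
Let $s(y)$ solve \eqref{ODE}, and let
\[
 \widehat U=\{(y,p)\in\RR\times N: Z_{s(y)}(p)=Z_{s'(y)}(p)=0\}.
\]
Then $\widehat U$ is an annulus, and its projection to $N$ is a complete immersion of mean curvature $H$. The immersion is proper if $j_2\ne0$ and lies in a slab if $j_2=0$. For fixed $j_2\ge4\sqrt H$ it is an embedding if $j_1$ is small.
\end{lemma}

\begin{proof}
On $\widehat U$ we have $Z_{s''}=2\theta>0$. By \eqref{perp}, the gradient of $Z_{s'}$ along $\partial B_s$ has length $2$ there. Hence $\widehat U$ is smooth, its projection to $N$ is an immersion tangent to the spheres $\partial B_{s(y)}$, and $y:\widehat U\to\RR$ is a proper submersion.

Choose $y$ with $C'(y)=0$, and coordinates on $\omega^\perp$ in which $\omega'$ points in the first direction. Then
\begin{equation}\label{greatcircle}
 Z_{s'}=-W\,\bigl\langle\xi,\,(j_1/a,\,0,\,j_2/R)\bigr\rangle\qquad\text{on }\partial B_s .
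\end{equation}
So the fiber is a circle and $\widehat U$ is an annulus. Completeness and the assertions about $j_2$ follow from the periodicity of $C$.

On $\widehat U$ we have $dy=-dZ_{s'}/2\theta$, so $|dy|=1/\theta$. Taylor's formula gives $Z_{s(y_0)}=\theta(y-y_0)^2+O(|y-y_0|^3)$ there. Thus $\Delta Z_{s(y_0)}=2/\theta=2\theta\mu$ along $y=y_0$. By \eqref{hess}, the mean curvature is $H$.

If $j_1=0$, the fibers are parallels of the spheres $\partial B_s$. They miss the poles, so $|\nu|<1$ and the profile curve is a graph over the axis. The surface is therefore embedded. Its quotient by the period is compact, so embeddedness persists for small $j_1$.
\end{proof}

\section{A subharmonicity lemma}

\sub{The inscribed ball}
From now on $M$ is a properly embedded $H$-surface. It bounds a closed mean convex region $\Omega$, and $n$ is the outward normal. On $M$ we have $S=\sigma g+S_0$ with $S_0$ traceless. The tensor $S_0$ is divergence free; this is the holomorphicity of the Abresch--Rosenberg differential \cite{AR04}. Let $\pm q$, with $q\ge0$, be its eigenvalues. Then
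\[
 \Delta\log q=2K\qquad\text{wherever }q>0,
\]
where $K=\det A+\nu^2$ is the Gauss curvature.

\begin{definition}
For $p\in M$, let
\[
 \bar\mu(p)=\sup_{p'\in M\setminus\{p\}}\Bigl(-\sigma(p)-\frac{\ip{\ell(p)}{\Phi(p')}}{\rho(p,p')}\Bigr).
\]
Equivalently, $\bar\mu(p)$ is the least $\mu$ such that $Z_{s(p,\mu)}\ge0$ on $M$.
\end{definition}

By \eqref{structure}, the expression in parentheses extends continuously to the blow-up of the diagonal in $M\times M$, with value $S_0(\ee,\ee)$ in the unit direction $\ee$. By \S\ref{tangent}, it is negative when $|h-h'|$ is large. Hence $\bar\mu$ is finite and continuous, $\bar\mu\ge q$, and the supremum is attained if $\bar\mu>q$.

When $\bar\mu(p)>0$, the ball defined by $s(p,\bar\mu(p))$ has connected interior, disjoint from $M$, and outward normal $n$ at $p$. It therefore lies in $\Omega$.

\begin{lemma}\label{key}
On the set where $\bar\mu>0$,
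\[
 \Delta\log\bar\mu\ \ge\ 2K+H\Bigl(\bar\mu-\frac{q^2}{\bar\mu}\Bigr)
\]
in the viscosity sense. That is, the inequality holds at $p$ for every smooth function $\mu\ge\bar\mu$, defined near $p$, with $\mu(p)=\bar\mu(p)$.
\end{lemma}

\begin{proof}
If $\mu(p)=q(p)$, then $\log\mu-\log q$ has a local minimum at $p$, and we are done. So suppose $\mu(p)>q(p)$. Let $s=s(\cdot,\mu(\cdot))$. The function $\ip{s(\cdot)}{\Phi(\cdot)}$ of two points of $M$ is nonnegative, and it vanishes at $(p,p')$ for some $p'\ne p$. Primes now denote values at $p'$.

\emph{Step 1: the second derivative test.}
We have $\nabla T=-\nu A$ and $\nabla\nu=AT=(S_0-\sigma)T$, so $\nabla\sigma=(S_0-\sigma)\beta$. Thus \eqref{structure} gives
\begin{equation}\label{ds}
 ds=-d\Phi\circ P-\beta\,s-\gamma\,\Phi,\qquad P=\mu-S_0,\qquad \gamma=\nabla\mu+(\mu+S_0)\beta .
\end{equation}
Define $v\in T_pM$ by $\ip\ee{\Phi'}=\rho\ip\ee v$ for $\ee\in T_pM$. The first derivative test gives $\ip{ds}{\Phi'}=0$, that is, $\gamma=Pv$.

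The ball defined by $s(p)$ lies in $\Omega$ and touches $M$ at $p'$, so its outward normal there is $n'$. By \S\ref{tangent},
\[
 s(p)=\theta\,s(p',\mu/\theta^2),\qquad \theta:=\ip{\Lambda s(p)}{\Phi'}>0 .
\]
By \eqref{hess}, the Laplacian of our function in the second variable is $2\mu/\theta$.

For $\ee\in T_pM$, the vector $\ee+\ip\ee v\Phi$ has the same length as $\ee$ and is orthogonal to $\Phi'$ and $s$. By \eqref{perp} it projects to a vector $\ee^*\in T_{p'}M$, and $\ee\mapsto\ee^*$ is an isometry. Since $\gamma=Pv$, equation \eqref{ds} gives $\ip{ds(\ee)}{\ee^*}=-\ip{P\ee}\ee$. Now sum the second derivatives in the directions $(\ee_i,\theta\ee_i^*)$, where $\ee_1,\ee_2$ is an orthonormal basis. We obtain
\begin{equation}\label{second}
 0\le\ip{\Delta s}{\Phi'}-4\mu\theta+2\mu\theta=\ip{\Delta s-2\mu\Lambda s}{\Phi'} .
\end{equation}

\emph{Step 2: computation of the right side.}
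Put $Y=\ip\eta{\Phi'}$ and $\tau=S_0(T,T)$. Take the divergence of \eqref{ds}, using $\Div P=\nabla\mu$, \eqref{structure} and \eqref{Lambdas}. Modulo $s$ and the image of $ds$, which are orthogonal to $\Phi'$, the result is
\[
 \Delta s-2\mu\Lambda s\equiv-(\nabla\mu+\gamma+2\mu\beta)+2(\mu^2-q^2)\eta
 +\bigl(\varphi\ip PA-\Div\gamma-2\mu\kappa\varphi\bigr)\Phi .
\]
Since $\ip PA=2H\mu-2q^2-\tau/2H$, the right side of \eqref{second} equals $2(\mu^2-q^2)Y$ plus $\rho$ times
\begin{equation}\label{bracket}
 \Div\gamma-\ip{\nabla\mu+\gamma+2\mu\beta}v+(\sigma+\mu)\Bigl(2q^2+\frac\tau{2H}+2\mu(\kappa-H)\Bigr).
\end{equation}
Here
\[
 \Div\gamma=\mu\Delta\log\mu+\frac{|\nabla\mu|^2}\mu+\ip{\nabla\mu}\beta+\mu\Div\beta+\ip{S_0}{\nabla\beta}.
\]
Substituting $\gamma=Pv$ and $\nabla\mu=Pv-(\mu+S_0)\beta$, and using $S_0^2=q^2g$, we find
\[
 \frac{|\nabla\mu|^2}\mu+\ip{\nabla\mu}\beta-\ip{\nabla\mu+\gamma+2\mu\beta}v
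 =-\frac{\mu^2-q^2}\mu\,|v+\beta|^2+\mu|\beta|^2+S_0(\beta,\beta).
\]
Next, $2H\nabla\beta=AT\otimes T-\nu^2A$. Together with the Gauss equation, this gives
\begin{align*}
 2H\Div\beta&=\tau-\sigma|T|^2-2H\nu^2,\\
 2H\ip{S_0}{\nabla\beta}&=q^2|T|^2-\sigma\tau-\nu^2(2q^2+\tau/2H),\\
 2K&=2H^2+2\nu^2-2q^2-\tau/H-|T|^4/8H^2 .
\end{align*}
Since $|T|^2=1-\nu^2$, it follows that
\begin{align*}
 \Div\beta+|\beta|^2+2q^2+\tau/2H+2\sigma(\kappa-H)&=-2K,\\
 \ip{S_0}{\nabla\beta}+S_0(\beta,\beta)+\sigma(2q^2+\tau/2H)&=-2q^2(\kappa-H).
\end{align*}
The left sides are the remaining coefficients of $\mu$ and of $1$ in \eqref{bracket}. So \eqref{second} becomes
\begin{equation}\label{almost}
 \rho\mu\,(\Delta\log\mu-2K)\ge(\mu^2-q^2)\,I,\qquad
 I:=\frac\rho\mu\,|v+\beta|^2-2Y-2\rho(\kappa-H).
\end{equation}
It remains to prove that $I\ge H\rho$.

\emph{Step 3: the sign.}
We have $\ip n{X'}=Y-\varphi\rho$ and $\ip X{X'}=b^{-2}-\rho$. Expanding $\ip{X'}{X'}=b^{-2}$ in the frame $\ee_1,\ee_2,n,\eta,bX$ at $p$, and pairing \eqref{Lambdas} with $\Phi'$, we get
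\begin{align*}
 \rho|v|^2&=2+2\varphi Y-\rho(\varphi^2+b^2),\\
 \rho\ip\beta v&=\theta-1+b^2\rho+\kappa\varphi\rho-(\sigma-\mu)Y .
\end{align*}
Also $b^2+2\kappa\sigma+|\beta|^2=0$. Therefore
\[
 \mu I=2\theta+2\mu Y+\rho\,(2H\mu-\varphi^2).
\]
Both $p$ and $p'$ lie on the boundary of one ball. By \eqref{muphi},
\[
 \theta=w'/w,\qquad \mu=H(1-c^2)/w^2,\qquad \varphi=-2Hc/w .
\]
From the definitions, $2HY=1-\ip G{G'}-b^2\rho$. Thus, by \eqref{ballids},
\begin{align*}
 w^2\mu I&=2ww'+(1-c^2)\bigl(1-\ip G{G'}\bigr)-\bigl(1-c^2+2H^2(1+c^2)\bigr)\rho\\
 &=2H^2(1-c^2)WW'\\
 &\qquad+\Bigl[ww'+2H^2(1+c^2)\ip{G^\perp}{G'^\perp}+\bigl(1-c^2+2H^2(1+c^2)\bigr)\zeta\zeta'\Bigr].
\end{align*}
The formula for $w^2$ in \eqref{ballids} and the Cauchy--Schwarz inequality give
\[
 ww'\ge4H^2|G^\perp||G'^\perp|+(1-c^2+4H^2)|\zeta\zeta'| .
\]
Since $c^2<1$, the bracket is nonnegative. Finally $\rho\le2WW'$, so
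\[
 w^2\mu I\ge H^2(1-c^2)\rho=w^2\mu H\rho. \qedhere
\]
\end{proof}

\section{An area estimate}

\begin{lemma}\label{area}
If $M$ has finite genus, then
\[
 \sup_{h_0\in\RR}\ \int_{M\cap\{|h-h_0|\le1\}}(1+|A|^2)<\infty .
\]
In particular, $M$ has finite topology.
\end{lemma}

\begin{proof}
Let $\chi_0:\RR\to[0,1]$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. Put $\chi=\chi_0(h-h_0)$ and $M'=M\cap\{|h-h_0|\le2\}$. The constants implied by $\lesssim$ are independent of $h_0$.

Since $\Delta h=-2H\nu$, the divergence theorem shows that
\[
 \int_{M\cap\{h=r\}}|\nabla h|-2H\operatorname{area}(\Omega\cap\{h=r\})
\]
is the same for all regular values $r$. The second term is bounded, so by the coarea formula
\begin{equation}\label{a1}
 \int_{M'}(1-\nu^2)\lesssim1 .
\end{equation}

Suppose $\nu(p)>0$. By \eqref{vertical}, $Z_{s(p,\bar\mu(p))}$ is negative on the open vertical segment of length $2\nu/(\bar\mu+b^2/2H)\le1$ going down from $p$. These segments miss $M$, so they are pairwise disjoint. The same holds for upward segments where $\nu<0$. A slab has finite volume, so
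\begin{equation}\label{a2}
 \int_{M'}\frac{\nu^2}{1+\bar\mu}\lesssim1 .
\end{equation}

Next we use Ilmanen's localization of the Gauss--Bonnet theorem \cite{Ilm95}. Let $M_r=M\cap\{|h-h_0|\le r\}$, with $h_0\pm r$ regular values. The curvature of $\partial M_r$ in $N$ is at most $|A|/|\nabla h|$. By Fenchel's theorem in $\RR^3\supset\Sp^2$, the integral of $1+|A|/|\nabla h|$ over each boundary curve is at least $2\pi$. Hence
\[
 -\int_{M_r}K\le4\pi\operatorname{genus}(M)+\int_{\partial M_r}\Bigl(1+\frac{2|A|}{|\nabla h|}\Bigr).
\]
Multiply by $-(\chi_0^8)'(r)$ and integrate over $r>0$. This gives $-\int\chi^8K\lesssim1+\int\chi^7(1+|A|)$. Since $2K=4H^2+2\nu^2-|A|^2$, we conclude that
\begin{equation}\label{a3}
 \int_M\chi^8|A|^2\lesssim1+\int_M\chi^6 .
\end{equation}

Now let $f=\log\max(\bar\mu,1)$. Then
\[
 \Delta f\ge H(\bar\mu-q-1)-|A|^2
\]
in the viscosity sense. Where $\bar\mu>1$ this follows from Lemma~\ref{key}. Elsewhere $f$ is at its minimum and the right side is nonpositive. The right side is continuous, so the inequality also holds in the sense of distributions \cite{Ish95}.

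Test it against $\chi^8$. We have $|\Delta\chi^8|\lesssim\chi^6$, $q\lesssim1+|A|^2$, and
\[
 \chi^6f\le\chi^6\sqrt{\bar\mu}\le\varepsilon\chi^8\bar\mu+\chi^4/\varepsilon
\]
for every $\varepsilon>0$. With \eqref{a3}, this yields
\begin{equation}\label{a4}
 \int_M\chi^8(1+\bar\mu)\lesssim1+\int_M\chi^4 .
\end{equation}
By \eqref{a1}, the Cauchy--Schwarz inequality, \eqref{a2} and \eqref{a4},
\[
 \int_M\chi^4\lesssim1+\Bigl(\int_{M'}\frac{\nu^2}{1+\bar\mu}\Bigr)^{1/2}\Bigl(\int_M\chi^8(1+\bar\mu)\Bigr)^{1/2}
 \lesssim1+\Bigl(\int_M\chi^4\Bigr)^{1/2}.
\]
Thus $\int\chi^4\lesssim1$, and \eqref{a3} completes the estimate.

By the monotonicity formula, each unbounded component of $M\cap\{|h|>r\}$ has area bounded below in $\{r<|h|<r+2\}$. So $M$ has finitely many ends, and hence finite topology.
\end{proof}

\section{The proof of Theorem~\ref{main}}

Let $M$ be as in the theorem. By Lemma~\ref{area}, its ends are annular. Abresch and Rosenberg \cite{AR04} proved that a complete $H$-surface in $N$ with $H>0$ and $S_0\equiv0$ is a rotational sphere. Hence $q\not\equiv0$.

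\sub{The conformal structure of an end}\label{conformal}
An end $E$ is conformally $(\RR/2\pi\mathbf Z)\times[0,t_*)$, with coordinate $x+it$ and $t_*\le\infty$. The Abresch--Rosenberg differential is $f\cdot(dx+i\,dt)^2$, where $f$ is holomorphic and, after normalization, $|f|(dx^2+dt^2)=q\,g$. We claim that $t_*=\infty$ and that $f$ extends holomorphically to the puncture $t=\infty$.

Let $h_r=\min(|h|,r)$, where $r\ge1$. By Lemma~\ref{area}, the Dirichlet energy of $h_r$ is $O(r)$, and so is the integral of $q$ over $\{|h|\le r\}$. The mean of $h_r$ on the circle at $t$ is therefore $O(1+\sqrt{rt})$. By properness, this mean tends to $r$ as $t\to t_*$. Letting $r\to\infty$, we see that $t_*=\infty$.

Now take $l$ large and $r=\lambda l$, with $\lambda$ a large fixed constant. Then the means are at most $r/2$ for $t\le2l$. By the energy bound, the oscillation of $h_r$ on the circle at $t$ is $O(1)$ for a set of $t\in[l,2l]$ of measure at least $l/2$. Those circles lie in $\{|h|<r\}$. Hence $\int|f|\,dx=O(1)$ on one of them. Letting $l\to\infty$, we see that the Fourier modes of $f$ that grow with $t$ all vanish. This proves the claim.

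\sub{Where $q$ is positive}\label{positive}
On $\{q>0\}$ the metric $q\,g$ is flat. Let $\Delta_0$ be its Laplacian, and put $\psi=\log(\bar\mu/q)\ge0$. Lemma~\ref{key} says that
\begin{equation}\label{sinh}
 \Delta_0\psi\ge2H\sinh\psi .
\end{equation}
We apply the Keller--Osserman argument \cite{Oss57}. On a Euclidean disk $\{|x|<r\}$, the function $\psi_r=\sqrt{24/H}\;r/(r^2-|x|^2)$ satisfies $\Delta_0\psi_r\le H\psi_r^3/3\le2H\sinh\psi_r$, and it is infinite on the boundary. So if that disk immerses isometrically in $(\{q>0\},q\,g)$ with center $p$, the maximum principle gives
\begin{equation}\label{KO}
 \psi(p)\le\sqrt{24/H}\,/\,r .
\end{equation}

Choose flat coordinates with $q\,g=dx^2+dy^2$ and $S_0\partial_x=q\,\partial_x$. Let $s=s(\cdot,q(\cdot))$ and $\hat s=s/\sqrt q\in\Bb$. Apply \eqref{ds} with $\mu=q$, and put $\delta=\gamma(\partial_x)$. Since $P\partial_x=0$ and $P\partial_y=2q\,\partial_y$, we get
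\begin{equation}\label{shat}
 \hat s_x=-\frac\delta{2q}\,\hat s-\frac\delta{\sqrt q}\,\Phi,\qquad
 \hat s_y\equiv-2\sqrt q\,\Phi_y\mod\Span(\hat s,\Phi).
\end{equation}
In particular $(\hat s,\hat s_y)\in\Pp$.

By \eqref{hess} we have $\ip s{\Phi_{xx}}\equiv0$, so $\ip s{\Phi_{xxx}}=-\ip{s_x}{\Phi_{xx}}=-\delta/q$. The definition of $\bar\mu$ then gives
\begin{equation}\label{taylor}
 -(\bar\mu-q)\,O(r^2)\le\ip{s(x,y)}{\Phi(x+r,y)}=-\frac\delta{6q}\,r^3+O(r^4)
\end{equation}
for small $r$ of either sign.

Finally, let $\mathcal E=\hat s_{yy}-2\Lambda\hat s$. Differentiating the identities $\ip{\hat s_y}\Phi=0$, $\ip{\hat s_y}{\hat s}=0$, $\ip{\hat s_y}{\hat s_y}=4$ and $\ip{\Lambda\hat s}{\hat s}=-2$ in $y$, we find
\[
 \ip{\mathcal E}\Phi=\ip{\mathcal E}{\hat s}=\ip{\mathcal E}{\hat s_y}=0 .
\]
Differentiating the first of these in $x$ gives
\[
 \ip{\mathcal E}{\Phi_x}=-\ip{\mathcal E_x}\Phi,\qquad
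 \ip{\mathcal E}{\Phi_{xx}}=-2\ip{\mathcal E_x}{\Phi_x}-\ip{\mathcal E_{xx}}\Phi .
\]
By \eqref{shat}, the right sides are linear in $\delta$ and its derivatives of order at most $3$. The five vectors $\hat s,\Phi,\Phi_x,\hat s_y,\Phi_{xx}$ form a basis of $\hat s^\perp$, by \eqref{perp} and because $\ip{\Phi_{xx}}\Phi\neq0$. So $\mathcal E$ is a multiple of $\hat s$ up to terms of that kind. Pairing with $\Lambda\hat s$ identifies the multiple, and we obtain
\begin{equation}\label{approx}
 \hat s_{yy}=2\Lambda\hat s+\alpha(\hat s,\hat s_y)\,\hat s+\bigl(\text{terms linear in }\delta,\nabla\delta,\nabla^2\delta,\nabla^3\delta\bigr).
\end{equation}

\sub{Statement (2)}
Suppose $M$ is an annulus. By \S\ref{conformal}, it is conformally an infinite cylinder on which $f$ is bounded. So $f$ is a nonzero constant, and $q\,g$ is a complete flat metric. Letting $r\to\infty$ in \eqref{KO} gives $\bar\mu\equiv q$. By \eqref{taylor}, $\delta\equiv0$.

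On the universal cover $\RR^2$ of $M$, equations \eqref{shat} and \eqref{approx} now show that $\hat s$ depends only on $y$ and solves \eqref{ODE}. The map $(x,y)\mapsto(y,p(x,y))$ is a local isometry from a complete surface to the connected surface $\widehat U$ of Lemma~\ref{envelope}. It is therefore onto, and $M$ is the corresponding unduloid. Since $M$ is unbounded, $j_2\neq0$.

\sub{Bounded geometry of the ends}\label{bounded}
Let $\Gamma$ be an oriented closed curve in $M$ with conormal $\nu_\Gamma$, and let $D$ be a $2$-chain in $N$ spanning it. For a Killing field $\Xi$, put
\[
 \Flux(\Xi)=\int_\Gamma\ip\Xi{\nu_\Gamma}-2H\int_D\ip\Xi{n_D},
\]
as in \cite{KKS89}. Here $D$ is oriented so that it caps off the side of $M$ out of which $\nu_\Gamma$ points. By the first variation formula, this linear functional depends only on the homology class of $\Gamma$ in $M$, up to integer multiples of $8\pi H\,dh(\Xi)$. Thus the fluxes of simple closed curves in an annular end form a discrete set.

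We use this to bound the curvature; compare \cite{MTi16}. Suppose $|A|$ is unbounded on an end $E$, and blow up at points of almost maximal curvature. By Lemma~\ref{area} and monotonicity, a subsequence converges smoothly, with finite multiplicity, to a nonflat, properly embedded minimal surface in $\RR^3$. The limit has finite total curvature and genus zero. By the L\'opez--Ros theorem \cite{LR91}, it is a catenoid.

The waist of the catenoid lifts to simple closed curves in $E$ whose lengths $\varepsilon_i$ tend to $0$. Span them by small disks. Their fluxes tend to $0$, but they take the value $\pm\varepsilon_i(1+o(1))$ on a Killing field equal to the unit vector along the axis of the neck. This contradicts discreteness. So $M$ has bounded curvature.

By \S\ref{conformal}, we may shrink $E$ so that $q>0$ on it. We claim that $\inf_Eq>0$. Suppose that $q(p_i)\to0$ along a divergent sequence. Since $q$ and $\Delta\log q=2K$ are bounded, Harnack's inequality shows that $q\to0$ uniformly on intrinsic balls of any fixed radius about $p_i$. A pointed limit of vertical translates of $M$ is then a complete $H$-surface with $S_0\equiv0$, hence a sphere. This is impossible, because $M$ is connected and noncompact.

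Thus $\int_Eq=\infty$, so $f\ne0$ at the puncture. After shrinking $E$ again, $(E,q\,g)$ is a flat half-cylinder.

\sub{Statement (1)}
Let $t$ now denote the flat distance to $\partial E$. We make estimates at a point after translating that point to height $0$, and we let $\varepsilon>0$ decrease from line to line. By \S\ref{bounded} and elliptic estimates, all derivatives of $\Phi$, $\hat s$ and $\log q$ in the flat coordinates are bounded.

By \eqref{KO}, $\psi\to0$ as $t\to\infty$. Since $\Delta_0\psi\ge2H\psi$, the maximum principle gives $\psi=O(e^{-\varepsilon t})$. Taking $r=\pm e^{-\varepsilon t/2}$ in \eqref{taylor}, we see that $\delta$ decays exponentially. By interpolation, so do its derivatives.

On the universal cover of $E$, the function $t$ is affine in $(x,y)$. If $t_x\ne0$, then $t\to\infty$ along some ray $y=\text{const}$. By \eqref{shat}, the centers of the balls $B_{\hat s}$ stay bounded along that ray, contrary to properness. So we may assume that $t=y$, and the curves $y=\text{const}$ are closed.

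Give $\Pp$ a Riemannian metric invariant under the isometries of $N$, and let $\Psi_y$ be the flow of \eqref{ODE}. By \eqref{approx}, the curve $\mathbf c(y)=(\hat s,\hat s_y)(0,y)$ is an integral curve of this flow up to an error $O(e^{-\varepsilon y})$ in its velocity. It stays in a set $\{j_1^2+j_2^2\le\text{const}\}$, which is invariant under the flow and compact modulo isometries. On that set,
\begin{equation}\label{growth}
 \|D\Psi_y\|=O(1+y^2).
\end{equation}
Indeed, the period of \eqref{duffing} is a smooth function of $(C,C',e_1)$ wherever $e_0>0$ or $e_1<0$. (At $C=C'=0$ the equilibrium is then a nondegenerate center.) So the derivatives of $C(y)$ and $C'(y)$ with respect to the initial data grow at most linearly. Moreover $z(y)-z(0)=\int_0^yj_2/kR^2$, and $\omega(y)$ is obtained from $\omega(0)$ by the rotation with rotation vector $J\int_0^ya^{-2}$. This proves \eqref{growth}.

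By \eqref{growth}, the curve $y\mapsto\Psi_{-y}\mathbf c(y)$ has finite length, so it converges to some $\mathbf c_\infty\in\Pp$. Likewise, the curve $r\mapsto\Psi_{-r}\mathbf c(y+r)$, $r\ge0$, joins $\mathbf c(y)$ to $\Psi_y\mathbf c_\infty$ and has length $O(e^{-\varepsilon y})$. Let $s(y)$ be the solution of \eqref{ODE} with initial value $\mathbf c_\infty$. By \eqref{shat}, $(\hat s,\hat s_y)(x,y)$ is within $O(e^{-\varepsilon y})$ of $(s(y),s'(y))$, uniformly in $x$.

The point $p(x,y)\in E$ satisfies $Z_{\hat s}=Z_{\hat s_y}=0$, and these equations are uniformly transverse. Hence $(y,p(x,y))$ is exponentially close to the annulus $\widehat U$ determined by $s$, and the unit normals are exponentially close too. So a subend of $E$ is an exponentially small normal multigraph over an end of $\widehat U$. Since $E$ is embedded, its sheets are ordered by signed distance. Since it is connected, there is only one sheet. Elliptic estimates give the decay of higher derivatives, and properness gives $j_2\ne0$. This proves statement~(1).

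\sub{Statement (3)}
We first compute the flux of an unduloid in the direction of increasing $y$. Take a fiber $\Gamma$ at which $C'=0$, and span it by the cap $D=\partial B_s\cap\{Z_{s'}<0\}$. The cap is tangent to the unduloid along $\Gamma$ and has mean curvature $H+\mu$. So the first variation formula gives
\[
 \Flux(\Xi)=\int_D2\mu\ip\Xi n .
\]
This vanishes for the rotation about $\omega$. Let $\Xi_1,\Xi_2$ be the rotations about axes perpendicular to $\omega$ whose values at $\omega$ are the coordinate vectors used in \eqref{greatcircle}. Let $\Xi_3=\partial_h$, and put $L=\operatorname{diag}(2H,2H,\sqrt{b^2-c^2})$. By \eqref{ballids} and \eqref{muphi},
\[
 \bigl(\ip{\Xi_i}n\bigr)_{i=1}^3=\frac{L\xi}{|L\xi|}=:\mathbf n,\qquad
 \mu\,d\!\operatorname{area}=\frac{H(1-c^2)}{|L\xi|^2}\,d\xi .
\]
The Jacobian of $\xi\mapsto\mathbf n$ is $\det L/|L\xi|^3$. By \eqref{greatcircle}, therefore,
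\begin{equation}\label{flux}
 \bigl(\Flux(\Xi_i)\bigr)_{i=1}^3=\int_{\ip{\mathbf n}{\mathbf d}>0}\mathbf n\,F_c(\mathbf n)\,d\mathbf n,\qquad
 F_c=\frac{1-c^2}{\sqrt{4H^2+(1-c^2)(1-\mathbf n_3^2)}},
\end{equation}
where $\mathbf d$ is the unit vector in the direction of $L^{-1}(j_1/a,0,j_2/R)$.

The function $F_c$ is even in each coordinate, so each component of \eqref{flux} has the sign of the corresponding component of $\mathbf d$. Thus the vertical flux has the sign of $j_2$, and the rotational flux is a positive multiple of $J$.

Also $F_c$ is strictly decreasing in $c^2$. Suppose $(c,\mathbf d)$ and $(\tilde c,\tilde{\mathbf d})$ give the same vector \eqref{flux}, with $c^2\le\tilde c^2$. Pairing that vector with $\mathbf d$ shows that the two ends of the chain
\[
 \int_{\ip{\mathbf n}{\mathbf d}>0}\ip{\mathbf n}{\mathbf d}F_c
 \ \ge\int_{\ip{\mathbf n}{\mathbf d}>0}\ip{\mathbf n}{\mathbf d}F_{\tilde c}
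 \ \ge\int_{\ip{\mathbf n}{\tilde{\mathbf d}}>0}\ip{\mathbf n}{\mathbf d}F_{\tilde c}
\]
are equal. Hence $c^2=\tilde c^2$ and $\mathbf d=\tilde{\mathbf d}$. Now $c^2$ determines $a$ and $R$, and $j_1^2/a^2+j_2^2/R^2=4$ by \eqref{Ceq}. So the flux determines $J$ and $j_2$. These in turn determine the unduloid up to a vertical translation and a rotation fixing $J$.

Cut each end of $M$ along a distant curve $y=\text{const}$, leaving a compact piece $M_0$. After a small push into $\Omega$, each of these curves lies in an inscribed ball, so it bounds a disk $D_i\subset\Omega$ close to that ball. By statement~(1) and the invariance of flux, the flux of the end computed with $D_i$ is the flux of its unduloid. By the first variation formula, the sum of these fluxes is
\[
 -8\pi H\,d_0\,dh(\Xi),
\]
where $d_0\in\mathbf Z$ is the degree over $\Sp^2$ of the cycle $M_0+\sum D_i\subset\Omega$. We compute $d_0$ as an intersection number with a path from $h=-\infty$ to $h=+\infty$.

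Note that $N\setminus\Omega$ is connected. Suppose all the ends go up. Then $N\setminus\Omega$ reaches $h=+\infty$. If it also reaches $h=-\infty$, then $d_0=0$. Otherwise some path comes up from $h=-\infty$ in $\Omega$, misses the distant disks, crosses $M_0$ once, and continues to $h=+\infty$ outside $\Omega$; then $d_0=1$. In both cases the vertical fluxes have nonpositive sum. But each of them is positive, a contradiction. By symmetry, the ends cannot all go down.

So $N\setminus\Omega$ contains a path from $h=-\infty$ to $h=+\infty$. Hence $d_0=0$, and the fluxes sum to zero. If there are just two ends, reverse the parameter $y$ on one of them. The two unduloids then have the same flux, and statement~(3) follows. \qed

\begin{remark}
Geodesic balls would not serve in Lemma~\ref{key}. By \eqref{hess}, the boundaries of the balls \eqref{ball} are umbilic for the tensor $S$. Comparison with them therefore detects the holomorphic tensor $S_0$, whereas the traceless part of $A$ is not holomorphic. As $H\to0$ with $c$ fixed, the balls flatten to round horizontal disks. In this sense, being an envelope of these balls is the counterpart, for $H>0$, of being foliated by horizontal circles.
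\end{remark}

\begin{remark}
When the two unduloids in statement~(3) are not rotational, the proof shows that they have the same vector $J$, and hence the same cylinder of symmetry. We do not claim that they coincide. Flux cannot detect a displacement of one end relative to the other along that cylinder. The same question arises for the helicoidal ends in \cite{HW09}.
\end{remark}

\begin{thebibliography}{KKMS92}

\bibitem[AR04]{AR04} U. Abresch and H. Rosenberg, \emph{A Hopf differential for constant mean curvature surfaces in $\Sp^2\times\RR$ and $\mathbf H^2\times\RR$}, Acta Math. \textbf{193} (2004), 141--174.

\bibitem[And12]{And12} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. \textbf{16} (2012), 1413--1418.

\bibitem[AL15]{AL15} B. Andrews and H. Li, \emph{Embedded constant mean curvature tori in the three-sphere}, J. Differential Geom. \textbf{99} (2015), 169--189.

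\bibitem[Bre13]{Bre13} S. Brendle, \emph{Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. \textbf{211} (2013), 177--190.

\bibitem[Hau06]{Hau06} L. Hauswirth, \emph{Minimal surfaces of Riemann type in three-dimensional product manifolds}, Pacific J. Math. \textbf{224} (2006), 91--117.

\bibitem[HKS20]{HKS20} L. Hauswirth, M. Kilian and M. U. Schmidt, \emph{Properly embedded minimal annuli in $\Sp^2\times\RR$}, J. Integrable Syst. \textbf{5} (2020); arXiv:1210.5953.

\bibitem[HW09]{HW09} D. Hoffman and B. White, \emph{Axial minimal surfaces in $\Sp^2\times\RR$ are helicoidal}, arXiv:0909.2851.

\bibitem[Ilm95]{Ilm95} T. Ilmanen, \emph{Lectures on mean curvature flow and related equations}, Trieste, 1995.

\bibitem[Ish95]{Ish95} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. \textbf{38} (1995), 101--120.

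\bibitem[K\"as22]{Kas22} P. K\"ase, \emph{Screw motion surfaces of constant mean curvature in homogeneous $3$-manifolds}, arXiv:2203.10968.

\bibitem[KT24]{KT24} P. K\"ase and F. Torralbo, \emph{Invariant constant mean curvature tubes in homogeneous spaces}, arXiv:2412.16070.

\bibitem[KKMS92]{KKMS92} N. Korevaar, R. Kusner, W. H. Meeks III and B. Solomon, \emph{Constant mean curvature surfaces in hyperbolic space}, Amer. J. Math. \textbf{114} (1992), 1--43.

\bibitem[KKS89]{KKS89} N. Korevaar, R. Kusner and B. Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. \textbf{30} (1989), 465--503.

\bibitem[LR91]{LR91} F. J. L\'opez and A. Ros, \emph{On embedded complete minimal surfaces of genus zero}, J. Differential Geom. \textbf{33} (1991), 293--300.

\bibitem[MT22]{MT22} J. M. Manzano and F. Torralbo, \emph{Horizontal Delaunay surfaces with constant mean curvature in $\Sp^2\times\RR$ and $\mathbf H^2\times\RR$}, Camb. J. Math. \textbf{10} (2022); arXiv:2007.06882.

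\bibitem[Maz15]{Maz15} L. Mazet, \emph{Cylindrically bounded constant mean curvature surfaces in $\mathbf H^2\times\RR$}, Trans. Amer. Math. Soc. \textbf{367} (2015), 5329--5354.

\bibitem[Mee88]{Mee88} W. H. Meeks III, \emph{The topology and geometry of embedded surfaces of constant mean curvature}, J. Differential Geom. \textbf{27} (1988), 539--552.

\bibitem[MR05]{MR05} W. H. Meeks III and H. Rosenberg, \emph{The theory of minimal surfaces in $M\times\RR$}, Comment. Math. Helv. \textbf{80} (2005), 811--858.

\bibitem[MTi16]{MTi16} W. H. Meeks III and G. Tinaglia, \emph{The geometry of constant mean curvature surfaces in $\RR^3$}, arXiv:1609.08032.

\bibitem[Oss57]{Oss57} R. Osserman, \emph{On the inequality $\Delta u\ge f(u)$}, Pacific J. Math. \textbf{7} (1957), 1641--1647.

\bibitem[PR99]{PR99} R. Pedrosa and M. Ritor\'e, \emph{Isoperimetric domains in the Riemannian product of a circle with a simply connected space form and applications to free boundary problems}, Indiana Univ. Math. J. \textbf{48} (1999), 1357--1394.

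\bibitem[Ros02]{Ros02} H. Rosenberg, \emph{Minimal surfaces in $M^2\times\RR$}, Illinois J. Math. \textbf{46} (2002), 1177--1195.

\end{thebibliography}

\end{document}
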